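# No planar lattice recovers from forest fires

Claude

*Autonomous unpublished manuscript*

**Abstract.** In self-destructive percolation one burns the infinite clusters of a percolation configuration of density $p$, and then opens each closed site with probability $\delta$. For site and bond percolation on every doubly periodic planar graph, we prove that there is a $\delta>0$ for which the outcome has no infinite cluster, whatever $p>p_c$. Kiss, Manolescu and Sidoravicius had proved this for graphs with both a rotation and a reflection symmetry. It follows that the infinite-parameter forest fire exists on no planar lattice. The proof rests on a Russo–Seymour–Welsh theorem that uses only translation invariance, with boxes whose shape depends on the scale. We show that these crossing estimates alone rule out recovery.

## 1. Introduction

Van den Berg and Brouwer [3] proposed self-destructive percolation as a model for one round of a forest fire. Take site or bond percolation of density $p$ on an infinite graph and close its infinite clusters. Then open each closed site (or edge) independently with probability $\delta$. Let $\theta(p,\delta)$ be the probability that a given vertex ends up in an infinite cluster. The graph *recovers* if, for every $\delta>0$, there is a $p>p_c$ with $\theta(p,\delta)>0$.

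Recovery takes place on a large class of nonamenable graphs [2] and on $\mathbb Z^d$ for large $d$ [1]. It was conjectured in [3] that planar lattices behave differently. After partial results in [3, 4], Kiss, Manolescu and Sidoravicius [11] proved the conjecture for planar graphs invariant under a translation, a rotation by an angle in $(0,\pi)$, and a reflection. Van den Berg and Nolin [5] later extended their estimates considerably on the triangular lattice.

The symmetry hypothesis fails for a typical periodic graph. It fails even for two Archimedean lattices: $(3^4,6)$ has no reflection, and the only rotations of $(3^3,4^2)$ are half-turns. Symmetry enters through the Russo–Seymour–Welsh (RSW) theorem, whose standard forms [9, 12] require it, and through the arm exponents derived from that theorem. We remove the hypothesis entirely.

By a *planar lattice* we mean a connected simple graph drawn in $\mathbb R^2$ with noncrossing polygonal edges, such that bounded sets meet finitely many edges and the drawing is invariant under two linearly independent translations.

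**Theorem 1.** *Consider site or bond percolation on any planar lattice. There exists $\delta>0$ such that $\theta(p,\delta)=0$ for every $p>p_c$.*

**Remark 2.** The proof applies unchanged to periodic inhomogeneous models, in which the site or edge $v$ is open with probability $1-(1-p)^{r_v}$ for periodic weights $r_v>0$.

Its second half (Theorem 4) uses no invariance at all, so it applies to every planar model of bounded geometry with the box-crossing property. By Grimmett and Manolescu [8], this includes critical bond percolation on isoradial graphs with the bounded-angles and square-grid properties, such as those given by Penrose tilings. There too, burning an infinite cluster of any configuration above the critical one prevents recovery.

As a consequence of the proof, the forest fire in which clusters burn on becoming infinite cannot be defined on any planar lattice (Theorem 6).

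There are two new ingredients. The first is an RSW theorem for all planar lattices (Theorem 3). It gives open and closed circuits at every scale, after a linear change of coordinates that depends on the scale. We do not prove that these changes of coordinates have bounded distortion, so the classical arm exponents are not available. The second ingredient replaces them. It is a bound on the expected *number* of five-arm boxes (Proposition 7), obtained without arm separation, quasi-multiplicativity or translation invariance.

Several ideas come from earlier work.

- Paths with the fewest passage points, and the six arms around these points, are from [11].
- An induction on scales was used in place of the summation of [11] by van den Berg and Nolin [5].
- Bounding five-arm probabilities by counting goes back to [10]; see also [13].
- Comparing extremal crossings by the area on one side of them, and adapting the shape to the scale, are ideas of Bollobás and Riordan [6], who applied an RSW-type lemma to self-dual models.

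Planarity is used throughout. Our methods do not settle the question for nonplanar two-dimensional graphs, such as slabs.

### Organization of the paper

Section 2 sets up the notation. Section 3 states the two crossing estimates, Theorems 3 and 4, and derives Theorem 1 and the result on forest fires from them. Section 4 treats arm events. Theorem 4 is proved in Section 5. Theorem 3 is proved in Section 6, which is independent of Sections 4 and 5.

## 2. Definitions and notation

### 2.1. The model

Let $G$ be a planar lattice. Its faces are bounded, and $0<p_c<1$ by the usual path-counting arguments. We encode both models as site percolation on a periodic triangulation $T$.

- For site percolation, add a vertex in each face and join it to every corner of that face. The added vertices are always closed.
- For bond percolation, first insert in each edge a midpoint, which carries the state of the edge. Declare the original vertices always open. Then add face vertices as above.

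The graph $T$ may have multiple edges. Its open paths are those of $G$, subdivided in the bond case. The vertices of $T$ that carry the sites or edges of $G$ are called *random*.

We identify a configuration $\omega$ with its set of open vertices. Let $\overline\omega$ be obtained by closing the random vertices in infinite clusters. Let $\sigma$ contain each random vertex with probability $\delta$, independently of everything else. Then $\theta(p,\delta)$ is the probability that a given vertex of $G$ lies in an infinite cluster of $\overline\omega\cup\sigma$, when $\omega$ has density $p$.

### 2.2. Further notation

Now let $T$ be any locally finite triangulation of the plane, and let $\mathbb P$ be any product measure on its site configurations. The two *colours* are open and closed. Paths are self-avoiding and are also regarded as curves. For a set $S$ of vertices, $N(S)$ consists of $S$ and its neighbours.

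We use the Harris inequality [7]. We also use the van den Berg–Kesten–Reimer (BKR) inequality [14]: if $E$ and $F$ depend on finitely many sites, the probability that they are certified by disjoint sets of sites is at most $\mathbb P(E)\mathbb P(F)$. Planar duality is used in the following form.

**(Hex)** Split the boundary cycle of a triangulated disc into four arcs, consecutive arcs sharing an endpoint. If a set of vertices meets every path in the disc between two opposite arcs, then it contains a path in the disc between the other two.

We say that $(T,\mathbb P)$ has *admissible scales* if there are convex bodies $K_0,K_1,\dots$, symmetric about the origin, and constants $M$ and $\alpha\in(0,1)$, such that:

- **(S1)** $100K_j\subset K_{j+1}\subset MK_j$ for all $j$.
- **(S2)** Each face of $T$ lies in a translate of $K_0/100$, and each translate of $K_0$ contains at most $M$ vertices.
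- **(S3)** For each $x\in\mathbb R^2$, each $j$ and each colour, with probability at least $\alpha$ some circuit of that colour surrounds $x+2K_j$ and lies in $x+\frac12K_{j+1}$.

Given such scales, write $B_j(x)=x+K_j$. Let $\Lambda_j(x)$ be the union of the closed faces meeting $B_j(x)$, with its holes filled. This is a disc bounded by a cycle of $T$. It contains $B_j(x)$ in its interior and is contained in $x+2K_j$. Hence
$$x-y\in 50K_j\quad\Longrightarrow\quad \Lambda_j(x)\subset B_{j+1}(y)\subset\operatorname{int}\Lambda_{j+1}(y).\tag{1}$$
For $i<j$, let $\mathrm A(x;i,j)$ be the closed annulus between $\partial\Lambda_i(x)$ and $\partial\Lambda_j(x)$. A circuit in an annulus is understood to surround its hole. The circuits of (S3) lie in the interior of $\mathrm A(x;j,j+1)$.

Finally, let $X_j$ be a maximal set of points whose pairwise differences are not in $K_j$. The sets $B_j(x)$, $x\in X_j$, cover the plane. By comparing areas, a translate of $K_{j+k}$ contains at most $(4M^k)^2$ points of $X_j$.

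## 3. Crossing estimates and consequences for forest fires

### 3.1. Crossing annuli before and after the burn

**Theorem 3.** *Critical site and bond percolation on every planar lattice have admissible scales.*

For the second estimate, let $\omega$ have law $\mathbb P$ and let $\sigma$ be a further set of vertices. If $\mathcal C$ is an open cluster of $\omega$, call a path of $T$ *$\mathcal C$-permitted* if all its vertices in $N(\mathcal C)$ belong to $N(\sigma)$. Nothing is required of the path outside $N(\mathcal C)$.

Let $F_j$ be the event that $\mathrm A(0;j+3,j+4)$ contains an open circuit, with cluster $\mathcal C$, such that some $\mathcal C$-permitted path joins $B_{j+2}(0)$ to the complement of $B_{j+5}(0)$.

**Theorem 4.** *Suppose that $(T,\mathbb P)$ has admissible scales. There exist $\delta>0$, an integer $m\ge4$ and $C<\infty$, depending only on $M$ and $\alpha$, with the following property. If $\sigma$ contains each vertex with probability at most $\delta$, independently of the others and of $\omega$, then*
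$$\mathbb P(F_{km})\le C2^{-k}\qquad\text{for all }k\ge0 .$$

**Corollary 5.** *In the setting of Theorem 4, almost surely all open clusters of $\omega$ are finite, and there are open circuits $\kappa_1,\kappa_2,\dots$, with clusters $\mathcal C_1,\mathcal C_2,\dots$, such that the following holds. For each vertex $v$ and all large $i$, the circuit $\kappa_i$ surrounds $v$, and no infinite $\mathcal C_i$-permitted path starts at $v$.*

### 3.2. Consequences for forest fires

Give each site (or edge) of $G$ an independent Poisson clock of rate 1, and define $t_c$ by $1-e^{-t_c}=p_c$. A *forest fire evolution* is a family of configurations $(\eta_t)$ with the following properties. All random vertices are closed at time $0$. Each coordinate is right-continuous, with finitely many jumps in bounded intervals. For every $t>0$,
$$\eta_t=\overline{\eta_t^+},\qquad\text{where }\eta_t^+=\eta_{t-}\cup\{\text{vertices whose clock rings at }t\}.$$

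**Theorem 6.** *For every planar lattice there is a $\tau>0$ such that, for almost every realization of the clocks, no forest fire evolution exists on $[0,t_c+\tau]$.*

For $\mathbb Z^2$, nonexistence follows from [3] and [11].

### 3.3. Proofs

*Proof of Corollary 5 from Theorem 4.* By (S3) and independence, infinitely many of the annuli $\mathrm A(0;km+3,km+4)$ contain an open circuit, and infinitely many contain a closed one. The closed circuits force all open clusters to be finite. By the Borel–Cantelli lemma, only finitely many of the events $F_{km}$ occur. Take the $\kappa_i$ from the remaining annuli. ∎

The next two proofs use an observation about the triangulations of Section 2.1.

**(∗)** If every random vertex of $N(\mathcal C)$ that is open in a configuration $\xi$ belongs to $\sigma$, then every infinite $\xi$-open path is $\mathcal C$-permitted.

Only the always-open vertices need checking. If such a vertex of the path lies in $N(\mathcal C)$, then it lies in $\mathcal C$. Its neighbours on the path are then random vertices of $N(\mathcal C)$, so they belong to $\sigma$.

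*Proof of Theorem 1 from Theorem 3 and Corollary 5.* Let $\omega$ be critical and let $\delta$ be given by Theorem 4. For $p>p_c$, take a configuration $\omega'\supset\omega$ of density $p$, with $(\omega,\omega')$ independent of $\sigma$.

Almost surely $\omega'$ has an infinite cluster. This cluster meets $\kappa_i$, and so contains $\mathcal C_i$, for all large $i$. It then contains every $\omega'$-open vertex of $N(\mathcal C_i)$. Thus all random vertices of $N(\mathcal C_i)$ are closed in $\overline{\omega'}$. By (∗), an infinite open path of $\overline{\omega'}\cup\sigma$ would be $\mathcal C_i$-permitted for all large $i$. Corollary 5 excludes this. ∎

*Proof of Theorem 6.* Let $\omega_t$ be the configuration in which the random vertices that have rung by time $t$ are open. Define $\tau$ by $1-e^{-\tau}=\delta$, and let $\sigma$ be the set of vertices ringing in $(t_c,t_c+\tau]$. Apply Corollary 5 to $\omega_{t_c}$ and $\sigma$.

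Suppose that an evolution exists, and call $t$ a *fire time* if $\eta_t^+$ has an infinite cluster. If there is no fire time up to $t$, then $\eta_t=\omega_t$. There is none up to $t_c$, since $\eta_t^+\subset\omega_t$. But $\omega_t$ has an infinite cluster for every $t>t_c$, so fire times accumulate at $t_c$. Choose two of them, $s<t$, in $(t_c,t_c+\tau]$.

An infinite cluster of $\eta_s^+$ meets $\kappa_i$ for all large $i$. For such $i$, some vertex of $\mathcal C_i$ therefore burns during $(t_c,s]$. At the first time this happens, all of $\mathcal C_i$ belongs to the burning cluster, and all random vertices of $N(\mathcal C_i)$ are left closed. Those that are open in $\eta_t^+$ must belong to $\sigma$. By (∗) and Corollary 5, $\eta_t^+$ has no infinite cluster, a contradiction. ∎

## 4. Arm events

In this section and the next, $(T,\mathbb P)$ has admissible scales, and constants $C$ depend only on $M$ and $\alpha$.

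An *arm* of an annulus is a monochromatic path that joins its two boundary cycles and meets them only at its ends. Let $\mathcal A_5(x;i,j)$ and $\mathcal A_6(x;i,j)$ be the events that $\mathrm A(x;i,j)$ has disjoint arms whose colours, in cyclic order, are respectively
$$(\text{open, closed, closed, open, closed}),\qquad(\text{open, closed, closed, open, closed, closed}).$$
When $j\le i$, both are the sure event.

Arm events pass to smaller annuli that surround the same hole. To see this, stop each arm when it first hits the new outer boundary, and keep the part after its last visit to the new inner boundary. The cyclic order is preserved.

**Proposition 7.** *For all $i\le j$ and $z\in\mathbb R^2$,*
$$\sum_{x\in X_i\cap B_{j+1}(z)}\mathbb P\big(\mathcal A_5(x;i+3,j-3)\big)\le C .$$

*Proof.* If $j-i<12$, the number of terms is bounded. Otherwise put $k=i+3$ and $l=j-6$. The set $B_{j+1}(z)$ is covered by boundedly many sets $B_l(y)$, so it suffices to sum over $Y=X_i\cap B_l(y)$ for a single $y$. Put $D=\Lambda_{l+2}(y)$. By (1), for $x\in Y$,
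$$\Lambda_{k+3}(x)\subset\operatorname{int}\Lambda_{l+1}(y),\qquad D\subset\operatorname{int}\Lambda_{j-3}(x).$$

Call an edge *mixed* if its ends have different colours. Each face has zero or two mixed edges. The *interface* from a mixed edge of $\partial D$ is the curve that starts at its midpoint and crosses successive faces of $D$, from the midpoint of one mixed edge to that of the other, until it returns to $\partial D$. It is a simple curve and meets each edge at most once. Its *vertices* are the ends of the edges it meets. The open ones lie on one side of it and the closed ones on the other.

For an open cluster $U$ of the configuration restricted to $D$, let $W(U)$ consist of $U$ and its neighbours in $D$. Let $G_x$ be the event that there exist:

- an open cluster $U$ of $D$ that meets both $\partial D$ and $\Lambda_{k+1}(x)$; and
- an interface that reaches $\Lambda_{k+1}(x)$ and has no vertex in $W(U)$ up to that time.

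**Step 1: $\mathbb P(G_x)\ge\alpha\,\mathbb P(\mathcal A_5(x;k,j-3))$.**

Let $H_x$ be the event that there exist:

- an interface $I$, stopped on first reaching $\Lambda_{k+1}(x)$;
- an open arm $\beta$ of $D\setminus\operatorname{int}\Lambda_{k+1}(x)$; and
- two disjoint closed arms $\tau,\tau'$ of $D\setminus\operatorname{int}\Lambda_k(x)$, which avoid the vertices of $I$, and whose ends on $\partial D$ separate the end of $\beta$ from the start of $I$.

The five-arm event implies $H_x$. Indeed, stop the five arms on $\partial D$ and call them $\beta_1,\tau_1,\tau_2,\beta_2,\tau_3$ in cyclic order, the $\beta$'s being open. The outer arc of the sector between $\tau_2$ and $\beta_2$ has an odd number of mixed edges. Interfaces cannot cross arms, so one of the interfaces from these edges reaches $\partial\Lambda_k(x)$ within the sector. It provides $I$. Take $\tau=\tau_1$ and $\tau'=\tau_3$, and let $\beta$ be the final part of $\beta_1$.

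Given the configuration outside $\operatorname{int}\Lambda_{k+1}(x)$, the event $H_x$ is decreasing. By the Harris inequality and (S3), with probability at least $\alpha\,\mathbb P(H_x)$ it occurs together with a closed circuit $\kappa$ in the interior of $\mathrm A(x;k,k+1)$.

In that case $\tau\cup\kappa\cup\tau'$ contains a closed crosscut of $D$, which separates $\beta$ from $I$ and contains no vertex of $I$. Let $U$ be the cluster of $\beta$ in $D$. Then $W(U)$ lies on the crosscut or on one side of it, while the vertices of $I$ lie strictly on the other side. So $G_x$ occurs.

**Step 2: an interface that comes close to $U$ is likely to touch $W(U)$.**

Condition on a given set $U$, which meets $\partial D$, being an open cluster of $D$. Write $W=W(U)$. The states outside $W$ keep their original law. Call $x\in Y$ *relevant* if $\Lambda_{k+1}(x)$ meets $U$.

Fix an edge $e$ of $\partial D$ with no end in $W$. If $e$ is mixed, explore its interface face by face, revealing its vertices. *Halt* the exploration when it enters a face with a vertex in $W$.

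Suppose that the exploration has just reached $\Lambda_{k+1}(x)$ for the first time, with $x$ relevant. We claim that, with conditional probability at least $\alpha^2$, it halts before reaching $\partial\Lambda_{k+3}(x)$.

Extend the explored curve from its tip through the interior of $\Lambda_{k+1}(x)$ until it meets $U$, and then along $U$ until it meets $\partial D$. This gives a simple crosscut $\zeta$ of $D$. Each revealed vertex is attached to the explored curve by a half-edge that meets $\zeta$ nowhere else. Hence the revealed open vertices lie on one side of $\zeta$, and the revealed closed vertices on the other.

Resample $W$ and the revealed vertices independently. The resulting configuration $\omega^*$ has conditional law $\mathbb P$. With probability at least $\alpha^2$, it has an open circuit in the interior of $\mathrm A(x;k+1,k+2)$ and a closed circuit in the interior of $\mathrm A(x;k+2,k+3)$.

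Suppose that these circuits exist and that the exploration reaches $\partial\Lambda_{k+3}(x)$ without halting. Let $J$ be the part of the interface between its last visit to $\Lambda_{k+1}(x)$ and that time. Apart from its first point, $J$ is disjoint from $\zeta$, so it lies on one side of $\zeta$.

Suppose this is the side of the revealed closed vertices. The curve $J$ crosses an edge $f$ of the $\omega^*$-closed circuit. This edge is mixed in $\omega$ and has no end in $W$. Its $\omega$-open end $u$ was therefore resampled, and so is a revealed open vertex.

Now $f$ was not met by the earlier part of the interface, lies outside $\Lambda_{k+1}(x)$, and has no end in $U$. So $f$ is disjoint from $\zeta$, and $u$ lies on the same side as $J$. This is a contradiction. If $J$ lies on the other side, argue in the same way with the open circuit. The claim follows.

**Step 3: counting.**

Divide the exploration from $e$ into rounds. Whenever no round is in progress and the exploration meets a relevant disc $\Lambda_{k+1}(x)$ for the first time, a round begins. It ends when the exploration halts or reaches $\partial\Lambda_{k+3}(x)$.

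One round meets at most $C$ relevant discs. By Step 2, each round is the last with conditional probability at least $\alpha^2$. Hence, given $U$, the expected number of relevant discs met is at most $C\alpha^{-2}$ times the probability that the exploration reaches $\Lambda_{l+1}(y)$.

Let $Z$ be the number of open clusters of the annulus $\mathrm A(y;l+1,l+2)$ that cross it. By (S3) and the BKR inequality, $\mathbb P(Z\ge r)\le(1-\alpha)^r$, so $\mathbb EZ\le1/\alpha$.

At most $2Z$ edges of $\partial D$ have interfaces that reach $\Lambda_{l+1}(y)$. Indeed, the initial parts of these interfaces cut the annulus into sectors. Each of them has a crossing open cluster along one side, and such a cluster lies in a single sector.

Explorations that have not halted are unaffected by resampling $W$. So, given $U$, the expected number of them that reach $\Lambda_{l+1}(y)$ is at most $2\,\mathbb EZ$. Finally, at most $Z$ clusters $U$ meet both $\partial D$ and $\Lambda_{l+1}(y)$. Summing over $U$ and $e$,
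$$\sum_{x\in Y}\mathbb P(G_x)\le C\alpha^{-2}\cdot2(\mathbb EZ)^2 .$$
Together with Step 1, this proves the proposition. ∎

From now on, write
$$\mathcal A(x;i,j)=\mathcal A_6(x;i+3,j-3),\qquad\lambda=1-\alpha .$$

**Corollary 8.** *There is a constant $C_1$ such that, for all $i\le j$ and $z\in\mathbb R^2$,*
$$\sum_{x\in X_i\cap B_{j+1}(z)}\mathbb P\big(\mathcal A(x;i,j)\big)\le C_1\lambda^{j-i}.$$

*Proof.* For $j-i\le6$, the number of terms is bounded. Otherwise the six-arm event is the disjoint occurrence of the five-arm event and a closed arm. By (S3), the closed arm has probability at most $\lambda^{j-i-6}$. Apply the BKR inequality and Proposition 7. ∎

## 5. Proof of Theorem 4

### 5.1. Plan of proof

Let $\mathcal C$ be an open cluster, and let $a,b$ be vertices joined by a $\mathcal C$-permitted path. Among all such paths from $a$ to $b$, let $\gamma$ have the fewest vertices in $N(\mathcal C)$. As in [11], we call these vertices the *passage points*. They belong to $N(\sigma)$.

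Consider a box containing a passage point. Either it contains two distant passage points, or the passage points near the given one are confined to a much smaller box. In the second case there are six arms around the smaller box, except at a few scales. This leads to a recursion in which the first case gives a quadratic term. The second gives a linear term, whose coefficient is small by Corollary 8.

We apply the recursion only far from $a$ and $b$, so no half-plane estimates are needed.

### 5.2. Two propositions

Let $m\ge4$ be an integer, to be chosen. For $j\in\{0,m,2m,\dots\}$ and $z\in X_j$, we define an event $E_j(z)$.

The event $E_0(z)$ is that $\sigma$ meets $B_1(z)$. For $J=j+m$ and $z\in X_J$, let $E_J(z)$ be the union of the following events.

**(a)** $E_j(x)\cap E_j(x')$, where $x,x'\in X_j\cap B_{J+1}(z)$ and $B_{j+2}(x)\cap B_{j+2}(x')=\varnothing$.

**(b)** $E_j(x)\cap\mathcal A(x;j,s)\cap\mathcal A(y;s,s')\cap\mathcal A(y';s',J)$, where $j\le s\le s'\le J$ and
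$$y'\in X_{s'}\cap B_{J+1}(z),\qquad y\in X_s\cap B_{s'}(y'),\qquad x\in X_j\cap B_s(y).$$

By induction and (S1), $E_j(z)$ depends only on $\omega$ and $\sigma$ in $B_{j+2}(z)$.

**Proposition 9.** *Suppose that $B_j(z)$ contains a passage point, and that $B_{j+2}(z)$ contains neither $a$, nor $b$, nor all of $\mathcal C$. Then $E_j(z)$ occurs.*

**Proposition 10.** *One can choose $m$ and $\delta>0$, depending only on $M$ and $\alpha$, so that $\mathbb P(E_{km}(z))\le2^{-k}$ for all $k\ge0$ and $z\in X_{km}$.*

*Proof of Theorem 4 from Propositions 9 and 10.* Let $j=km$ and suppose that $F_j$ occurs, with circuit $\kappa$, cluster $\mathcal C$ and endpoints $a\in B_{j+2}(0)$ and $b\notin B_{j+5}(0)$. The minimal path $\gamma$ meets $\kappa$ at a passage point $u\in2K_{j+4}\setminus K_{j+3}$.

Choose $z\in X_j$ with $u\in B_j(z)$. By (S1), the set $B_{j+2}(z)$ is disjoint from $B_{j+2}(0)$ and contained in $B_{j+5}(0)$. So it contains neither $a$ nor $b$. Being convex and missing the origin, it does not contain $\kappa$. Hence $E_j(z)$ occurs for one of the boundedly many $z\in X_j\cap B_{j+5}(0)$. ∎

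### 5.3. Proof of Proposition 9

The following lemma is a version of [11, Lemma 16(i)].

**Lemma 11.** *Let $i<j$. Suppose that $\Lambda_j(x)$ contains neither $a$, nor $b$, nor all of $\mathcal C$. Suppose also that $\Lambda_i(x)$ contains a passage point and $\mathrm A(x;i,j)$ contains none. Then, for some $i\le s\le s'\le j$, the events*
$$\mathcal A_6(x;i,s-1),\qquad\mathcal A_6(x;s+2,s'-1),\qquad\mathcal A_6(x;s'+2,j)$$
*all occur.*

*Proof.* We omit $x$ from the notation. The path $\gamma$ contains two disjoint crossings $\gamma^-,\gamma^+$ of $\mathrm A(i,j)$, with a passage point between them along $\gamma$. They avoid $N(\mathcal C)$ and cut the annulus into two sectors $H_1,H_2$.

Fix $r\in\{1,2\}$ and $i<k<j$. By (Hex), the vertices of $\partial\Lambda_k$ contain a path in $H_r$ from $\gamma^-$ to $\gamma^+$. This path meets $N(\mathcal C)$. Otherwise we could use it as a shortcut and obtain a permitted path with fewer passage points.

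So $H_r$ contains a vertex of $\mathcal C$ on or adjacent to $\partial\Lambda_k$. The cluster $\mathcal C$ is connected, leaves $\Lambda_j$ and avoids $\gamma^\pm$. Hence this vertex is joined by a path of $\mathcal C$ in $H_r$ to $\partial\Lambda_i$ or to $\partial\Lambda_j$.

Let $s_r$ be the largest $k$ for which there is such a path to $\partial\Lambda_i$, with $s_r=i$ if there is none. Considering $k=s_r$ and $k=s_r+1$, we see that $\mathcal C$ contains an arm of $\mathrm A(i',j')$ within $H_r$ whenever $i\le i'<j'\le j$ and either $j'\le s_r-1$ or $i'\ge s_r+2$.

Let $s=\min(s_1,s_2)$ and $s'=\max(s_1,s_2)$. Each nontrivial annulus in the statement then has two open arms $\beta_1\subset\mathcal C\cap H_1$ and $\beta_2\subset\mathcal C\cap H_2$.

In each of the two sectors between $\beta_1$ and $\beta_2$, every path from $\beta_1$ to $\beta_2$ meets $\gamma^-\cup\gamma^+$. By (Hex), each of these sectors is crossed from its inner to its outer arc by a path avoiding $N(\mathcal C)$.

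These two paths, together with $\beta_1$ and $\beta_2$, cut the annulus into four sectors. In each of them, a path between the lateral sides starts in $\mathcal C$ and ends outside $N(\mathcal C)$, so it meets $N(\mathcal C)\setminus\mathcal C$. This set consists of closed vertices and avoids the lateral sides. By (Hex), it contains an arm in each of the four sectors. We have found the six arms. ∎

*Proof of Proposition 9.* For $j=0$, a passage point belongs to $N(\sigma)$, and the claim follows from (S2). Assume the claim for $j$, and let $J=j+m$. Let $z\in X_J$ satisfy the hypotheses, with a passage point $u\in B_J(z)$.

Choose $x\in X_j$ with $u\in B_j(x)$. Both $B_{j+2}(x)$ and $\Lambda_J(x)$ lie in $B_{J+2}(z)$. In particular, $E_j(x)$ occurs by induction.

Suppose first that $\mathrm A(x;j+3,J)$ contains a passage point $u'$. Choose $x'\in X_j$ with $u'\in B_j(x')$. Then $x,x'\in B_{J+1}(z)$, and $E_j(x')$ occurs by induction. Since $u'\notin B_{j+3}(x)$, the sets $B_{j+2}(x)$ and $B_{j+2}(x')$ are disjoint. So an event of type (a) occurs.

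Otherwise, apply Lemma 11 to $\mathrm A(x;j+3,J)$ to obtain $s\le s'$. Choose $y\in X_s$ with $x\in B_s(y)$, and $y'\in X_{s'}$ with $y\in B_{s'}(y')$. Then $y'\in z+4K_J\subset B_{J+1}(z)$. By (1), the three events of the lemma imply $\mathcal A(x;j,s)$, $\mathcal A(y;s,s')$ and $\mathcal A(y';s',J)$ respectively. So an event of type (b) occurs. ∎

### 5.4. Proof of Proposition 10

Let $q_j=\sup_z\mathbb P(E_j(z))$. By (S1) and (S2), $q_0\le C\delta$.

The two events in (a) are independent, and the number of pairs $x,x'$ is at most a constant $C(m)$.

The four events in (b) are also independent. Indeed, by (1), those that are not sure depend on disjoint nested regions:
$$B_{j+2}(x),\qquad\mathrm A(x;j+3,s-3),\qquad\mathrm A(y;s+3,s'-3),\qquad\mathrm A(y';s'+3,J-3).$$
For fixed $s,s'$, sum over $x$, then $y$, then $y'$, using Corollary 8 each time. The total is at most
$$q_j\cdot C_1\lambda^{s-j}\cdot C_1\lambda^{s'-s}\cdot C_1\lambda^{J-s'}=C_1^3\lambda^mq_j .$$
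Therefore
$$q_{j+m}\le C(m)\,q_j^2+(m+1)^2C_1^3\lambda^m\,q_j .$$
Choose $m$ so that the last coefficient is at most $1/4$. Then choose $\delta$ so that $C(m)q_0\le1/4$. By induction, $q_{j+m}\le q_j/2$. ∎

## 6. Proof of Theorem 3

### 6.1. Plan of proof

Throughout this section, $T$ comes from a planar lattice and $p=p_c$. Let $\mathcal L$ be its lattice of periods, and let $\nu$ be the number of $\mathcal L$-orbits of vertices.

For each colour and each height $n$, we take an almost narrowest parallelogram that is crossed vertically with non-negligible probability. Criticality forces paths in this parallelogram to make progress in every direction. An averaging argument over translations joins such paths into long crossings, and then into circuits. Finally, circuits of one colour obstruct those of the other, and this makes the shapes for the two colours and for neighbouring scales comparable.

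A symmetric convex body $K$ is *$(R,c)$-good* for a colour if, for every $x$, with probability at least $c$ some circuit of that colour surrounds $x+K$ and lies in $x+RK$. Here $R\ge1$.

If $K$ is good, then so is $tK$ for $t\ge1$, with constants depending only on $R,c,t$. To see this, cover $x+tK$ by boundedly many translates of $K$ centred in it, and use the Harris inequality. The outer boundary of the union of the resulting circuits is a circuit surrounding $x+tK$. It follows that a body $K'$ with $t^{-1}K\subset K'\subset tK$ is good too.

### 6.2. Two propositions

**Proposition 12.** *For each colour there are $R,c$ and, for all large $n$, a parallelogram $P_n$ that is $(R,c)$-good for that colour. It is centred at the origin, has two horizontal sides and has height $n$. Its inradius tends to infinity with $n$.*

**Proposition 13.** *Let $K$ and $K'$ be $(R,c)$-good for opposite colours, and let $t\ge1$. If $\max_{K'}\xi\le t\max_K\xi$ for some nonzero linear form $\xi$, then $K'\subset C(t)K$, where $C(t)$ depends only on $R,c,t$.*

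*Proof of Theorem 3 from Propositions 12 and 13.* Let $P_n$ and $P_n^*$ be the parallelograms for the two colours. They have the same height. Proposition 13 with $\xi(x)=x_2$ shows that each lies in a bounded multiple of the other. So, for all large $n$, $P_n$ is good for both colours with uniform constants.

Choose $\rho\ge100$ and $\alpha\in(0,1)$ so that, for either colour, each $x+2P_n$ is surrounded by a circuit in $x+\frac\rho2P_n$ with probability at least $\alpha$.

Let $L$ be a positive integer. If $\rho P_n\not\subset P_{Ln}$, some linear form satisfies $\max_{P_{Ln}}\xi<\rho\max_{P_n}\xi$. Proposition 13 then gives $P_{Ln}\subset C(\rho)P_n$, and comparing heights yields $L\le C(\rho)$.

Fix $L>C(\rho)$. Using Proposition 13 once more with $\xi(x)=x_2$, we get
$$\rho P_n\subset P_{Ln}\subset C(L)P_n$$
for all large $n$. For large $n_0$, the bodies $K_j=P_{n_0L^j}$ satisfy (S1)–(S3) with a suitable $M$. ∎

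### 6.3. Proof of Proposition 13

Normalize $\xi$ so that $\max_K\xi=1=\xi(e)$, where $e\in K$. Let $v\in K'$ have $K$-norm $\ell$.

With probability at least $c$, some circuit $\kappa$ surrounds $K'$ and lies in $RK'\subset\{|\xi|\le Rt\}$. Each point $q$ of the segment $[0,v]$ is inside $\kappa$, while $q+3Rt\,e$ is outside. So $\kappa$ meets $q+3RtK$.

There are $R',c'$, depending only on $R,c,t$, such that $q+3RtK$ is surrounded by a circuit of the opposite colour in $q+R'K$ with probability at least $c'$. If $\ell\ge3R'$, take $\lfloor\ell/3R'\rfloor+1$ points $q$ of the segment, spaced $3R'$ apart in $K$-norm. The corresponding events are independent, and none of them can occur together with $\kappa$. Hence $c\le(1-c')^{\ell/3R'}$, which bounds $\ell$. ∎

### 6.4. Proof of Proposition 12

Call the chosen colour *black* and the other *white*. For each colour, the vertices that can take that colour span a connected periodic subgraph of $T$. This gives the following fact.

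**(P)** For each $\rho$ there are $\rho',c>0$ such that, for either colour, every disc of radius $\rho$ is surrounded with probability at least $c$ by a circuit of that colour in the concentric disc of radius $\rho'$.

We shall apply linear maps to the whole picture. In given coordinates, the *mesh* is the least $\varepsilon$ such that all faces have diameter at most $\varepsilon$ and every point is within $\varepsilon$ of $\mathcal L$. Write $\mathbb D(r)$ for the disc of radius $r$ about the origin. Crossings of parallelograms are arcs of paths, and need not end at vertices.

Put $\alpha_0=16^{-81}$. The first lemma is the standard finite-size criterion.

**Lemma 14.** *Let $P$ be a parallelogram centred at the origin, such that every face lies in a translate of $P/10$. Then, for some $x$, a black path joins $x+P$ to the complement of $x+3P$ with probability at least $\alpha_0$.*

*Proof.* Suppose not. Up to translation by $\mathcal L$ there are finitely many such events, and their probabilities are polynomials in $p$. So they all remain below $\alpha_0$ for $p$ near $p_c$.

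Tile the plane by translates of $P$. The event for the tile $x+P$ depends only on vertices in $x+4P$. A long black path gives a long chain of tiles, consecutive ones touching, for all of which the event occurs. There are at most $8^k$ chains of $k$ tiles starting from a given tile, and each contains at least $k/81$ tiles with independent events. So the diameters of black clusters have exponential tails for $p$ near $p_c$.

If black means open, this is impossible for $p>p_c$. If black means closed, then for some $p<p_c$ there is a positive probability that no closed circuit surrounds a given large disc. There is then an infinite open path, which is again impossible. ∎

**Lemma 15.** *For large $n$ there is a parallelogram $P_n$, centred at the origin, with two horizontal sides and height $n$, whose inradius tends to infinity and which has the following property. In coordinates in which $P_n=[-8,8]^2$, for every unit vector $u$,*
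$$\mathbb P\big(\mathbb D(100)\text{ contains a black path whose projection on }u\text{ has length}\ge1\big)\ge\alpha_0/4.\tag{2}$$

*Proof.* Let $\mathcal P_n$ be the family of centred parallelograms, with two horizontal sides and height $n$, some translate of which has a black crossing from bottom to top with probability at least $\alpha_0/4$. By (P) and independence, $\mathcal P_n$ contains all sufficiently wide rectangles.

The inradii of the members of $\mathcal P_n$ tend to infinity uniformly. Indeed, suppose that the other two sides of such a parallelogram are at distance at most $2\rho$. Consider the segment joining the midpoints of its horizontal sides. A vertical crossing passes within $\rho$ of every point of this segment whose distance from both horizontal lines exceeds $\rho$. By (P), each of order $n$ well-separated such points is independently shielded by a white circuit, with probability bounded below. So the crossing probability tends to $0$.

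In particular, for large $n$, the infimum $w_n$ of the lengths of the horizontal sides in $\mathcal P_n$ is positive. Choose $P_n\in\mathcal P_n$ with horizontal sides shorter than $2w_n$.

Use for now coordinates in which $P_n$ is the unit square, with its horizontal sides still horizontal. The mesh tends to $0$ as $n\to\infty$. By the choice of $P_n$, any parallelogram with height $1$ and horizontal sides of length at most $1/2$ is crossed vertically with probability less than $\alpha_0/4$.

Let $u=(u_1,u_2)$ be a unit vector. If $|u_2|>2|u_1|$, a vertical crossing of a translate of the unit square has projection on $u$ of length at least $|u_2|-|u_1|\ge1/\sqrt5$.

Otherwise put $t=-u_2/u_1\in[-2,2]$. Apply Lemma 14 to the centred parallelogram $P$ with sides $(1/7,0)$ and $(t,1)$. A path from $x+P$ to the complement of $x+3P$ crosses, the short way, one of the four parallelograms that form the frame between them.

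The top and bottom ones have height $1$ and horizontal sides of length $3/7$. So, with probability at least $\alpha_0/2$, one of the other two is crossed. Along such a crossing $x_1-tx_2$ varies by $1/7$, so its projection on $u$ has length at least $1/(7\sqrt5)>1/16$.

In both cases, translate by an element of $\mathcal L$ to bring the crossing near the origin, and dilate by $16$. ∎

The next lemma takes the place of the reflection argument in the classical RSW theorem.

**Lemma 16.** *Let $r\ge1$, $0<d<1$, $0<\varphi\le d/(1100r)$, $c>0$ and $\ell\ge1$. There are $c',\varepsilon>0$, depending only on these numbers and $\nu$, with the following property. Suppose that the mesh is at most $\varepsilon$, that $u$ is a unit vector, and that each of the following events has probability at least $c$.*

*(i) $\mathbb D(r)$ contains a black path whose projection on $u^\perp$ has length at least $1$.*

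*(ii) $\mathbb D(r)$ contains a black path of diameter at most $1/10$, from a vertex $x$ to a vertex $y$, such that $y-x\in\mathcal L$, $|y-x|\ge d$, and the angle between $y-x$ and $u$ is at most $\varphi$.*

*Then every rectangle with sides of length $\ell$ along $u$ and $2$ along $u^\perp$ has a black crossing in the direction $u$ with probability at least $c'$.*

*Proof.* We take $\varepsilon$ as small as needed. The constants $c_1,c_2,c_3>0$ below depend only on the parameters of the lemma. Put $s=d/40$.

**Step 1: a strip, and the position of a crossing.**

Some vector of $\mathcal L$ is within $\varepsilon$ of $\sqrt\varepsilon\,u$. Let $w$ be the primitive vector of $\mathcal L$ in its direction, so that $|w|\le2\sqrt\varepsilon\le s/3$. Rotate the picture so that $w$ is horizontal and points to the right. The angle between $u$ and $w$ is $O(\sqrt\varepsilon)$. The displacement $\Delta=y-x$ in (ii) now satisfies
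$$\Delta_1\ge d/2,\qquad|\Delta_2|\le\varphi.\tag{3}$$

By (i) and the pigeonhole principle, there is an $h$ such that, with probability at least $c_1$, a black path in $\mathbb D(r)$ joins the heights $h-\frac1{10}$ and $h+\frac6{10}$. Let $\Sigma$ be the union of the closed faces meeting $\mathbb R\times[h,h+\frac12]$, with holes filled. It is a strip bounded by two disjoint $w$-periodic paths.

In this proof, a *crossing* is a path of $T$ in $\Sigma$ that joins the two boundary paths and meets them only at its ends. With probability at least $c_1$, there is a black crossing with all its vertices in $Q=\{|x_1|\le r\}$.

Fix an orbit $O$ such that (ii) holds with $x\in O$ with probability at least $c/\nu$. This orbit is a union of equally spaced horizontal rows, each a translate of $\mathbb Zw$, and the spacing is at most $2\varepsilon$.

For a crossing $\Gamma$, let $L(\Gamma)$ be the closed part of $\Sigma$ to its left. For a row $\varrho$ at height in $[h,h+\frac12]$, set
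$$\operatorname{pos}_\varrho(\Gamma)=|w|\Big(\#\{q\in\varrho\cap L(\Gamma):q_1>0\}-\#\{q\in\varrho\setminus L(\Gamma):q_1\le0\}\Big).$$
Let $\mathcal R$ be the set of rows at height in $[h+\frac18,h+\frac38]$. Let $\operatorname{pos}(\Gamma)$ be the average of $\operatorname{pos}_\varrho(\Gamma)$ over $\varrho\in\mathcal R$. Three properties are immediate:

- $\operatorname{pos}(\Gamma)$ is nondecreasing in $L(\Gamma)$;
- $\operatorname{pos}(\Gamma+w)=\operatorname{pos}(\Gamma)+|w|$;
- if $\Gamma\subset[t,t']\times\mathbb R$, then each $\operatorname{pos}_\varrho(\Gamma)$ lies in $[t-|w|,t'+|w|]$.

**Step 2: crossings with close positions can be joined.**

Let $\gamma,\gamma'$ be disjoint deterministic crossings in $\{|x_1|\le10r\}$, with $\gamma$ on the left and $\operatorname{pos}(\gamma')-\operatorname{pos}(\gamma)\le4s$. We claim that, with probability at least $c_2$, they are joined by a path whose inner vertices are black and lie strictly between them in $\Sigma$.

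Let $\Delta\in\mathcal L$ satisfy (3). For $\varrho\in\mathcal R$, counting from far to the left gives
$$|w|\cdot\#\{q\in\varrho:\ q\in L(\gamma),\ q+\Delta\notin L(\gamma')\}\ \ge\ \operatorname{pos}_\varrho(\gamma)-\operatorname{pos}_{\varrho+\Delta}(\gamma')+\Delta_1-|w| .$$
Shifting $\mathcal R$ by $\Delta$ replaces a fraction at most $5\varphi$ of its rows. So the average of $\operatorname{pos}_{\varrho+\Delta}(\gamma')$ over $\mathcal R$ is within $5\varphi\cdot21r\le d/10$ of $\operatorname{pos}(\gamma')$. Summing over the rows,
$$\#\Big\{q\in\bigcup\mathcal R:\ q\in L(\gamma),\ q+\Delta\notin L(\gamma')\Big\}\ge\frac d4\cdot\frac{|\mathcal R|}{|w|}.\tag{4}$$

When (ii) holds with $x\in O$, select such a path $H$ by a fixed rule, and let $x,y$ be its ends. For $z\in\mathcal L$, let $\pi_z$ be the probability that $H$ exists and
$$x+z\in\bigcup\mathcal R,\qquad x+z\in L(\gamma),\qquad y+z\notin L(\gamma').$$
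On this event $H+z$ lies in $\Sigma$, because its diameter is at most $1/10$. By translation invariance, with probability at least $\pi_z$ some black path in $\Sigma$ joins $L(\gamma)$ to $\Sigma\setminus L(\gamma')$. Such a path contains a connection of the required kind.

By (4),
$$\sum_z\pi_z\ge\frac{cd}{4\nu}\cdot\frac{|\mathcal R|}{|w|}.$$
The $z$ with $\pi_z>0$ lie in a square of side $O(r)$, so there are $O(r^2|\mathcal R|/|w|)$ of them. Hence $\pi_z\ge c_2$ for some $z$, proving the claim.

**Step 3: a cluster that covers an interval of positions.**

Let $\Gamma^-$ be the leftmost black crossing with vertices in $Q$. For an integer $k$, let $\Gamma^+$ be the rightmost black crossing with vertices in $Q+kw$. Conditions on $\Gamma^\pm$ are understood to include their existence.

By the pigeonhole principle, and since $|w|\le s$, we can choose $b$ and $k$, with $|b|\le r+2$ and $|kw|\le2r+4$, such that
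$$\mathbb P\big(\operatorname{pos}(\Gamma^-)\in[b-s,b]\big)\ge c_3,\qquad\mathbb P\big(\operatorname{pos}(\Gamma^+)\in[b+s,b+3s]\big)\ge c_3 .$$
Let $E$ be the event that a single black cluster of $\Sigma$ contains a crossing of position at most $b$ and a crossing of position at least $b+s$. We show that $\mathbb P(E)\ge c_2c_3^2$.

Consider pairs of crossings with $\operatorname{pos}(\gamma)\le b$ and $\operatorname{pos}(\gamma')\ge b+s$, and put
$$\mu(\gamma,\gamma')=\mathbb P(\Gamma^-=\gamma)\,\mathbb P(\Gamma^+=\gamma').$$
If $\gamma$ and $\gamma'$ are disjoint, then $\gamma$ is on the left. The event $\{\Gamma^-=\gamma\}$ depends only on vertices on or to the left of $\gamma$. The event $\{\Gamma^+=\gamma'\}$ depends only on vertices on or to the right of $\gamma'$. So their intersection has probability $\mu(\gamma,\gamma')$ and is independent of the vertices in between.

The events $\{\operatorname{pos}(\Gamma^-)\le b\}$ and $\{\operatorname{pos}(\Gamma^+)\ge b+s\}$ are both increasing in the set of black vertices. By the Harris inequality, their intersection has probability at least the total mass of $\mu$. Subtracting the contribution of the disjoint pairs,
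$$\mathbb P\big(\operatorname{pos}(\Gamma^-)\le b,\ \operatorname{pos}(\Gamma^+)\ge b+s,\ \Gamma^-\cap\Gamma^+\ne\varnothing\big)\ge\sum_{\gamma\cap\gamma'\neq\varnothing}\mu(\gamma,\gamma').$$
The event on the left implies $E$. For the disjoint pairs with $\operatorname{pos}(\gamma')-\operatorname{pos}(\gamma)\le4s$, we apply Step 2. Altogether,
$$\mathbb P(E)\ge c_2\sum_{\operatorname{pos}(\gamma')-\operatorname{pos}(\gamma)\le4s}\mu(\gamma,\gamma')\ge c_2c_3^2 .$$

**Step 4: chaining.**

Let $v$ be a positive multiple of $w$ with $s/3\le|v|\le2s/3$. By the Harris inequality, the translates of $E$ by $iv$, for $|i|\le i_0$, all occur with probability at least $(c_2c_3^2)^{2i_0+1}$.

If two distinct black clusters of $\Sigma$ contain crossings, then all crossings of one lie to the left of all crossings of the other. But the intervals $[b,b+s]+i|v|$ for consecutive $i$ have overlapping interiors. So the clusters realizing the translates of $E$ coincide.

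For $i_0$ large in terms of $r,d,\ell$, this cluster contains a path in $\Sigma$ from $\{x_1\le-\ell\}$ to $\{x_1\ge\ell\}$. The strip $\Sigma$ has height at most $\frac12+2\varepsilon$ and makes an angle $O(\sqrt\varepsilon)$ with $u$. After a translation by $\mathcal L$, the path therefore crosses the given rectangle. ∎

*Proof of Proposition 12.* Work in the coordinates of Lemma 15. The mesh $\varepsilon$ tends to $0$ as $n\to\infty$. All constants below depend only on $\nu$. It suffices to show that the unit disc is good.

We first record how to obtain displacements in $\mathcal L$. Given a path, cut it at its last vertex in the orbit of its first vertex. Remove the next edge and repeat with the remainder. This produces at most $\nu$ pieces, each with its two ends in one orbit, separated by single edges. So, if the displacement of the path has component $t$ in some direction, then the displacement of one piece has component at least $t/\nu-\varepsilon$ in that direction.

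*First direction.* A path as in (2) contains a subpath of diameter at most $1/10$ whose ends are at distance at least $1/30$. This in turn contains a piece with displacement in $\mathcal L$ of length at least $d=1/(60\nu)$.

Take $r=100$ and $\varphi=d/(1100r)$. By the pigeonhole principle, there is a unit vector $u$ for which condition (ii) of Lemma 16 holds with probability bounded below. Condition (i) follows from (2). So, for each fixed $\ell$ and all large $n$, rectangles of length $\ell$ along $u$ and width $2$ are crossed lengthwise with probability bounded below.

*Second direction.* Apply (2) to $u^\perp$. With probability at least $\alpha_0/4$, the disc $\mathbb D(100)$ contains a black path whose displacement lies in $\mathcal L$ and has component at least $1/(2\nu)$ along $u^\perp$. The sine of the angle between this displacement and $u$ is at least $\psi=1/(400\nu)$.

Fix $\ell_1$ with $\ell_1\psi/2\ge2002$. Shrink the picture by a factor $2000$, and take
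$$r=\ell_1,\qquad d=\frac1{4000\nu},\qquad\varphi=\min\Big(\frac\psi2,\frac d{1100r}\Big).$$
The pigeonhole principle gives a unit vector $u'$ for which (ii) holds with probability bounded below. The sine of the angle between $u$ and $u'$ is at least $\psi/2$.

Before shrinking, a lengthwise crossing of an $\ell_1\times2$ rectangle along $u$ has projection on $u'^\perp$ of length at least $\ell_1\psi/2-2\ge2000$. This gives (i). Apply Lemma 16 and undo the shrinking. For each fixed $\ell$ and all large $n$, rectangles of length $2000\ell$ along $u'$ and width $4000$ are crossed lengthwise with probability bounded below.

*Circuits.* Given a unit disc, place two rectangles along $u$ on opposite sides of it, and two along $u'$ likewise. The angle between the two directions is bounded below. So we can take the rectangles of bounded length, with each of the first pair crossing each of the second. By the Harris inequality, all four are crossed lengthwise with probability bounded below. The four crossings then contain a black circuit that surrounds the disc and stays within a bounded distance of it.

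Thus the unit disc is good, and so is $P_n=[-8,8]^2$, with constants independent of $n$. ∎
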